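# A complete classification of entire solutions and transition fronts of monostable equations on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every nondegenerate monostable $C^2$ reaction $f$, we parametrize all entire solutions $0\le u<1$ of $u_t=u_{xx}+f(u)$ by the finite measures on an interval. Neither concavity nor the KPP condition is assumed, so pushed fronts are included. Every transition front has asymptotic speeds and profiles, and its position is given up to $o(1)$ by an explicit formula. A transition front with a global mean speed is a traveling wave. For concave $f$, this gives the three conjectures of Hamel and Rossi on transition fronts.

## 1. Introduction

We consider entire solutions, defined for all $(t,x)\in\mathbb R^2$, of
$$u_t=u_{xx}+f(u),\tag{1}$$
where
$$f\in C^2([0,1]),\quad f(0)=f(1)=0,\quad f>0\text{ on }(0,1),\quad f'(0)=1,\quad f'(1)<0.\tag{H}$$
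Any $f'(0)>0$ can be scaled to $1$. Traveling waves $\varphi(x-ct)$ with $\varphi(-\infty)=1$ and $\varphi(+\infty)=0$ exist exactly for $c\ge c^*$, where $c^*\ge2$. The KPP condition $f(u)\le u$ implies $c^*=2$. If $c^*>2$, the minimal wave is called *pushed*.

An entire solution $0<u<1$ is a *transition front* if, for some function $X$, $u(t,X(t)+y)$ tends to $1$ as $y\to-\infty$ and to $0$ as $y\to+\infty$, uniformly in $t$. It has *global mean speed* $c$ if $(X(t)-X(s))/(t-s)\to c$ as $t-s\to\infty$.

### Known results

The following three works assume that $f$ is concave.

* Hamel and Nadirashvili [HN] built entire solutions from measures. They showed that these include every solution satisfying
$$\max_{|x|\le c|t|}u(t,x)\to0\quad\text{as }t\to-\infty,\text{ for some }c>c^*.\tag{$*$}$$
* Hamel and Rossi [HR] proved that, under $(*)$, a transition front has past and future speeds $c_-\le c_+$ and converges to the corresponding profiles. Also under $(*)$, they proved that an entire solution is a transition front exactly when it decays exponentially at $+\infty$. They conjectured that both statements hold without $(*)$, and that a front of global mean speed $c^*$ is a traveling wave.
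* Guo, Wang and Zhou [GWZ] recently proved the Hamel–Nadirashvili conjecture in all dimensions: every entire solution is a limit of finite superpositions of waves. Their proof gives a decomposition into critical and noncritical parts, with measure representations.

For nonconcave reactions, families of entire solutions and fronts are constructed and studied in [Z, TZZ, AHLTZ]. I know of no classification in that setting.

### New results

Put $c(\lambda)=\lambda+1/\lambda$ and define $\lambda_*\in(0,1]$ by $c(\lambda_*)=c^*$. For $0<\lambda\le\lambda_*$, let $\varphi_\lambda$ be the wave of speed $c(\lambda)$ with $\varphi_\lambda(0)=1/2$. Write $\varphi_*=\varphi_{\lambda_*}$ and
$$e_\lambda(t,x)=e^{-\lambda x+(1+\lambda^2)t}.$$
Let $\mathcal M$ be the space of finite nonnegative measures on $[-\lambda_*,\lambda_*]$, with the weak topology. Let $\mathcal S$ be the space of entire solutions $0\le u<1$, with locally uniform convergence.

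**Theorem 1.** *Assume* (H). *There is a homeomorphism $\nu\mapsto u_\nu$ from $\mathcal M$ onto $\mathcal S$ such that:*

(a) *$u_{\delta_{\pm\lambda}}=\varphi_\lambda(\pm x-c(\lambda)t)$ for $0<\lambda\le\lambda_*$, and $u_{\delta_0}$ is the $x$-independent solution equal to $1/2$ at $t=0$;*

(b) *$u_\nu(\cdot+\tau,\cdot+h)$ corresponds to the measure $e_\lambda(\tau,h)\,\nu(d\lambda)$;*

(c) *$u_\nu\le u_{\nu'}$ if and only if $\nu\le\nu'$.*

If $\nu\ne0$ has compact support in $(0,\lambda_*]$, define a position $X(t)$, probability measures $\pi_t$ and a *mixture* $W_\nu$ by
$$\int e_\lambda(t,X(t))\,d\nu=1,\qquad d\pi_t=e_\lambda(t,X(t))\,d\nu,\qquad W_\nu(t,x)=\int\varphi_\lambda(x-X(t))\,d\pi_t.\tag{2}$$

**Theorem 2.** *Assume* (H). *Let $0<u<1$ be any entire solution. Write $u=u_\nu$, and let $\lambda_{\min}$ and $\lambda_{\max}$ be the extreme points of $\operatorname{supp}\nu$.*

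(a) *The limit $\Lambda=-\lim_{x\to+\infty}x^{-1}\log u(t,x)$ exists and is independent of $t$. It equals $\max(\lambda_{\min},0)$, except that $\Lambda=1/\lambda_*$ when $\lambda_{\min}=\lambda_*$. The solution is a transition front if and only if $\Lambda>0$.*

(b) *Suppose $u$ is a transition front, and put $c_-=c(\lambda_{\max})\le c_+=c(\lambda_{\min})$. The function $X$ in* (2) *is convex, $X'(t)\to c_\pm$ as $t\to\pm\infty$, and*
$$\sup_x|u(t,x)/W_\nu(t,x)-1|\to0\quad\text{as }t\to\pm\infty.$$
*In particular, $u(t,X(t)+\cdot)$ converges in $C^2(\mathbb R)$, with no further shift, to $\varphi_{\lambda_{\max}}$ as $t\to-\infty$ and to $\varphi_{\lambda_{\min}}$ as $t\to+\infty$. Moreover, $u_x<0$ and $c_-|u_x|\le u_t\le c_+|u_x|$.*

(c) *A transition front with $c_-=c_+$ is a traveling wave. This applies to every front with a global mean speed, including the speed $c^*$.*

For concave $f$, Theorem 1 overlaps with the one-dimensional case of [GWZ], which we do not use. The advance is the classification for all reactions satisfying (H), together with the sharp asymptotics of Theorem 2. Our method is restricted to one dimension.

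Without concavity, sums of solutions need not be supersolutions, and averages need not be subsolutions. We show instead that the relative error of the mixture (2) is bounded by the derivative of a bounded functional of $\pi_t$. This gives barriers of Fife–McLeod type [FM]. An arbitrary solution is then identified by a two-intersection argument. Averages of waves and the recovery of a measure from the remote past go back to [HN]. Intersection arguments were used for related purposes in [HR, DGM].

## 2. Standard tools

Write $\mathcal N[u]=u_t-u_{xx}-f(u)$ and $Q(s)=s-f(s)$. Fix $K$ with $|Q(s)|\le Ks^2$ and $|Q'(s)|\le Ks$. The *linear equation* is $v_t=v_{xx}+v$. Limits of solutions are locally uniform, and subsequences are extracted by parabolic estimates.

**(T1) Waves** [AW]. We have $\varphi_\lambda'=-P_\lambda(\varphi_\lambda)<0$, with $P_\lambda$ strictly increasing in $\lambda$. At $+\infty$, $-\varphi_\lambda'/\varphi_\lambda$ tends to $\lambda$ if $\lambda<\lambda_*$, and to $1/\lambda_*$ if $\lambda=\lambda_*$. Every nonconstant solution $\mathbb R\to[0,1]$ of $\varphi''+c(\lambda)\varphi'+f(\varphi)=0$ is a translate of $\varphi_\lambda$.

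**(T2) Spreading** [AW]. Let $c<c^*$. A solution with nonzero initial data in $[0,1]$ tends to $1$ uniformly on $|x|\le ct$. Consequently, each $u\in\mathcal S$ tends to $0$ uniformly on $|x|\le c|t|$ as $t\to-\infty$.

**(T3) Steepness** [DGM, Theorem 1.12]. The minimal wave is steeper than every other entire solution. With reflection, this gives $|u_x|\le P_{\lambda_*}(u)\le Lu$ for all $u\in\mathcal S$ and a constant $L$. Hence, if $u(t,\xi)<\varphi_*(\xi-h)$, then $u(t,x)<\varphi_*(x-h)$ for all $x\le\xi$.

**(T4) Sturm's principle** [DGM, §2.1]. Suppose the difference of two solutions is initially piecewise continuous, with successive signs $+,-,+$. Then at no later time does it have signs $-,+,-$ at points $x_1<x_2<x_3$. This conclusion is preserved by pointwise limits.

**(T5) Widder's theorem** [W]. A nonnegative entire solution of the linear equation equals $\int_{\mathbb R}e_\lambda\,d\mu$ for a unique nonnegative measure $\mu$. In particular, ordered solutions have ordered measures.

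By (T3) and comparison with linear equations, $u(t+\tau,x+h)/u(t,x)$ is bounded above and away from zero for bounded $(\tau,h)$, uniformly over positive $u\in\mathcal S$. Thus, if $u(t_k,x_k)\le\varepsilon_k\to0$, a subsequence of $u(t_k+\cdot,x_k+\cdot)/\varepsilon_k$ converges to a nonnegative entire solution of the linear equation.

## 3. Dependence of the waves on the speed

Fix $b\in(0,\lambda_*)$ and let $\lambda\in[b,\lambda_*)$. Write $\varphi=\varphi_\lambda$, $c=c(\lambda)$, $p=1/\lambda$ and $\psi=\psi_\lambda=\varphi+\varphi'/\lambda$. A dot denotes $\partial_c$. Constants in this section depend only on $f$ and $b$.

**Lemma 3.** *The function $\dot\varphi(y)$ has the sign of $y$. There are $\theta>0$ and $\Omega\in L^1(c^*,c(b))$ such that, for all $y$,*
$$\dot\varphi(y)^2+|\dot\psi(y)|\le\Omega(c)\big(\varphi_*(y)+e^{-\theta y}\varphi(y)\mathbf 1_{y>0}\big).$$

*Proof.* **Preliminary bounds.** Put $R=-\varphi'/\varphi$. There is $\kappa>0$ such that
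$$\kappa\le R(y)\le1/\lambda_*+K\varphi(y)\qquad(y\ge0).\tag{3}$$
The lower bound follows from $P_\lambda\ge P_b$. For the upper bound, $r(s)=P_{\lambda_*}(s)/s$ satisfies
$$sr'=-\frac{(r-\lambda_*)(r-1/\lambda_*)}r+\frac{Q(s)}{sr},\qquad r(0+)=1/\lambda_*,$$
so $r'\le K$ wherever $r\ge1/\lambda_*$.

The wave lies on the unstable manifold of the hyperbolic saddle $(1,0)$. It is therefore $C^1$ in $c$, and $\dot\varphi,\dot\varphi'$ are uniformly bounded for $y\le0$. Also
$$\dot\varphi''+c\dot\varphi'+\dot\varphi=-\varphi'+Q'(\varphi)\dot\varphi,\qquad\dot\varphi(0)=0.$$
The fundamental solution of the left side is at most $ye^{-\lambda y}$. Since $\varphi\le e^{-\kappa y}$ for $y\ge0$, Gronwall's inequality gives
$$\varphi(y)+|\dot\varphi(y)|\le Ce^{-\beta y^+}\tag{4}$$
for any fixed $0<\beta<\min(\kappa,b)$.

**The term $\dot\varphi^2$.** Write $\dot\varphi=-\varphi'h$. Then $(e^{cy}\varphi'^2h')'=e^{cy}\varphi'^2$, and the expression in parentheses vanishes at $-\infty$. So $h'>0$ and $h(0)=0$, which proves the sign assertion. For $y\ge0$,
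$$\dot\varphi^2\le Ce^{-\beta y}h\varphi\le Ce^{-\beta y/2}\varphi(y)\int_0^\infty e^{-\beta z/2}\,\partial_c\log\varphi(z)\,dz,$$
because $h$ increases and $h\le\kappa^{-1}\partial_c\log\varphi$. The last integral is integrable in $c$, since $\log(\varphi_b(z)/\varphi_*(z))\le Lz$. For $y\le0$, use (4) and $\varphi_*\ge1/2$.

**The term $\dot\psi$.** From $\psi'+p\psi=pQ(\varphi)$ we obtain
$$\psi(y)=p\int_{-\infty}^ye^{-p(y-z)}Q(\varphi(z))\,dz,\qquad
\dot\psi=\dot p\Big(\frac\psi p-pJ\Big)+p\int_{-\infty}^ye^{-p(y-z)}Q'(\varphi)\dot\varphi\,dz,\tag{5}$$
where $J(y)=\int_{-\infty}^y(y-z)e^{-p(y-z)}Q(\varphi(z))\,dz$. The factor $\dot p=(1-\lambda^2)^{-1}\ge1$ is integrable in $c$. For $y\le0$ we get $|\dot\psi|\le C\dot p$, as required. For $y>0$ there are two cases.

*Case 1: $\lambda\le\bar\lambda$ for a fixed $\bar\lambda<1$.* Constants may now depend on $\bar\lambda$. Put $\varepsilon=c-c^*$ and $D=p-R$. By (3) and $\dot p\ge1$, we have $D\ge\varepsilon-K\varphi$. Furthermore,
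$$D'=(R-\lambda)D+Q(\varphi)/\varphi.$$
Once $K\varphi\le(1-\bar\lambda)\varepsilon/4$, we have $D\ge\varepsilon/2$, and $D'\ge(1-\bar\lambda)D/2$ wherever $R\ge1$. As $D\le1/b$, it follows that $R\le1$ on $[Y,\infty)$ for some $Y\le C+C\log^+(1/\varepsilon)$.

With $\gamma=1/\bar\lambda-1$, this and (3) give
$$e^{-p(y-z)}\varphi(z)\le C\varphi(y)e^{-\gamma(y-\max(z,Y))^+}\qquad(0\le z\le y).$$
Insert this and (4) in (5), using the bound at $z=0$ for the part $z<0$. For $0<2\theta\le\min(\beta,\gamma)$ small enough,
$$|\psi|+|\dot\psi|\le C(1+y)^2e^{-2\theta(y-Y)}\varphi(y)\le C\varepsilon^{-1/2}e^{-\theta y}\varphi(y).\tag{6}$$

*Case 2: $\lambda_*=1$ and $\lambda\ge9/10$.* Here $\varphi\le\varphi_{9/10}$ on $[0,\infty)$, so the proof of (4) allows $\beta=4/5$. Then $\psi$ and the last integral in (5) are $O(e^{-y})$. Put $k=p-1\in[c-2,1/9]$. By (4),
$$|e^{pz}Q(\varphi(z))-e^zQ(\varphi_*(z))|\le Cke^{-|z|/3}.$$
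Since $(\partial_y+1)^2\varphi_*=Q(\varphi_*)$, the function $J$ equals $\varphi_*$ when $\lambda=1$. Hence
$$J(y)=e^{-ky}\varphi_*(y)+O\big(k(1+y)e^{-ky}e^{-y}\big).$$
By (3), $e^{-y}\le C\varphi_*(y)$. Thus $|\dot\psi|\le C\dot p\,\varphi_*$. ∎

**Lemma 4.** *There is a positive, even, continuous function $a$ on $(-\lambda_*,\lambda_*)$ such that $e^{\lambda y}\varphi_\lambda(y)\to a(\lambda)$ as $y\to+\infty$, locally uniformly in $\lambda\in(0,\lambda_*)$. The solution of $\vartheta'=f(\vartheta)$, $\vartheta(0)=1/2$, satisfies $e^{-t}\vartheta(t)\to a(0)$ as $t\to-\infty$.*

*Proof.* We have $(\log(e^{\lambda y}\varphi))'=\lambda\psi/\varphi$. So (6) gives existence, positivity and continuity of $a$ on $(0,\lambda_*)$, and the uniformity. Moreover,
$$\log(2a(\lambda))=\int_0^{1/2}\Big(\frac\lambda{P_\lambda(s)}-\frac1s\Big)ds.$$
By (5), $\psi(y)=\int_0^\infty e^{-z}Q(\varphi(y-\lambda z))\,dz$. As $|\varphi'|\le L\varphi$, this gives $P_\lambda(s)/\lambda=f(s)+O(\lambda s^2)$ when $\lambda\to0$. Thus $\log(2a(\lambda))$ tends to $\int_0^{1/2}(1/f(s)-1/s)\,ds$, which is $\lim_{t\to-\infty}\log(2e^{-t}\vartheta(t))$. ∎

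For $\sigma$ compactly supported in $(-\lambda_*,\lambda_*)$, put
$$v_\sigma=\int a(\lambda)e_\lambda\,d\sigma.$$
This solves the linear equation, with $|\partial_xv_\sigma|\le v_\sigma\le\partial_tv_\sigma\le2v_\sigma$.

## 4. Mixtures are approximate solutions

Let $\nu\ne0$ be supported in $[b,\lambda_*]$, and write $W=W_\nu$.

**Proposition 5.** *There is a weakly continuous function $F$ on the probability measures on $[b,\lambda_*]$, depending only on $f$ and $b$, such that $F(\pi_t)$ is $C^1$ in $t$ and*
$$|\mathcal N[W]|\le W\,\frac d{dt}F(\pi_t).$$

*Proof.* Brackets denote averages with respect to $\pi_t$. Differentiating (2) gives $X'=\langle\lambda c\rangle/\langle\lambda\rangle$. For bounded $G(\lambda)$, it also gives
$$\frac d{dt}\langle G\rangle=\langle\lambda(c-X')G\rangle=\frac1{2\langle\lambda\rangle}\iint\lambda\lambda'\,(c(\lambda)-c(\lambda'))(G(\lambda)-G(\lambda'))\,d\pi_t\,d\pi_t.\tag{7}$$
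With $y=x-X(t)$, direct computation gives
$$\mathcal N[W]=\langle\lambda(c-X')\psi(y)\rangle+\langle f(\varphi(y))\rangle-f(\langle\varphi(y)\rangle).$$
The difference of the last two terms is bounded by $C\iint(\varphi_\lambda(y)-\varphi_{\lambda'}(y))^2d\pi_t\,d\pi_t$.

Put $\omega(\lambda)=\int_{c^*}^{c(\lambda)}\Omega$. Take $\lambda<\lambda'$, and write $c'=c(\lambda')$ and $\omega'=\omega(\lambda')$. Lemma 3 and the Cauchy–Schwarz inequality give
$$(\varphi_\lambda-\varphi_{\lambda'})^2+(c-c')|\psi_\lambda-\psi_{\lambda'}|\le(c-c')(\omega-\omega')\big(\varphi_*+e^{-\theta y}\varphi_\lambda\mathbf 1_{y>0}\big).$$
Always $\varphi_*(y)\le2W$. If $y>0$ and $j=\lfloor y\rfloor$, then $\langle\varphi(j)\rangle\le CW$ and
$$(\omega-\omega')\varphi_\lambda(y)\le\omega\varphi_\lambda(j)-\omega'\varphi_{\lambda'}(j).$$
Therefore (7) yields
$$\frac{|\mathcal N[W]|}W\le C\sum_{j\ge0}e^{-\theta j}\,\frac{\frac d{dt}\langle\omega\varphi(j)\rangle}{\langle\varphi(j)\rangle}.$$
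All terms are nonnegative. The term $j=0$ is $\frac d{dt}\langle\omega\rangle$ and accounts for the contribution of $\varphi_*$.

By (7), $\langle\varphi(j)\rangle$ is nondecreasing in $t$. So we may take
$$F=C\sum_{j\ge0}e^{-\theta j}\left(\frac{\langle\omega\varphi(j)\rangle}{\langle\varphi(j)\rangle}+\|\omega\|_\infty\log\langle\varphi(j)\rangle\right).$$
The expressions in parentheses are weakly continuous, are $O(1+j)$, and have uniformly bounded continuous time derivatives. This gives the stated regularity. ∎

Extend $f$ to a $C^2$ function on $[0,\infty)$ such that $g(s)=f(s)/s$ has $g'<0$ on $[1,\infty)$.

**Lemma 6.** *Let $\varepsilon\in[0,1]$, and let $j\ge0$ be continuous on $[s,T]$ with $\int_s^Tj\le1$. There are functions $S^\pm$ on $[s,T]\times\mathbb R$ with $S^\pm(s)=e^{\pm\varepsilon}W(s)$,*
$$\pm\mathcal N[S^\pm]\ge jS^\pm,\qquad|\log(S^\pm/W)|\le C\Big(\varepsilon+\int_s^tj+F(\pi_t)-F(\pi_s)\Big).$$
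*Here $C$ depends only on $f$ and $b$.*

*Proof.* By (H), there are $\delta,\gamma>0$ such that
$$\pm\big(g(q)-g(e^{\pm r}q)\big)\ge\gamma r\quad\text{for }1-\delta\le q\le1,\ \ 0\le r\le2+2\|F\|_\infty.$$
For $q\le1-\delta$, the left side is at least $-C_1r$. Also $W_x<0$, and (T1) gives $-W_x\ge\kappa_1W$ wherever $W\le1-\delta$, with $\kappa_1=\kappa_1(f,b)>0$. Solve
$$r'+\gamma r=j+\tfrac d{dt}F(\pi_t),\quad r(s)=\varepsilon,\qquad\rho'=(\gamma+C_1)r/\kappa_1,\quad\rho(s)=0,$$
and set $S^\pm=e^{\pm r}W(t,x\mp\rho)$. With $W$ evaluated at $(t,x\mp\rho)$,
$$\pm\mathcal N[S^\pm]/S^\pm\ge j-\gamma r+\rho'|W_x|/W\pm\big(g(W)-g(e^{\pm r}W)\big)\ge j.$$
The last assertion follows by integrating the equation for $r$ and using $|W_x|\le LW$. ∎

We also need to locate the mixture. Suppose $0<\lambda'<\lambda''$ and $\nu([\lambda'',\lambda_*])\ge m>0$. For $t\le0$, (2) gives
$$c(\lambda'')t-C\le X(t)\le c^*t+C,\qquad e_\lambda(t,x)\le Ce^{(\lambda''-\lambda')^2t}\quad(0\le\lambda\le\lambda',\ x\ge X(t)).\tag{8}$$
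The last bound uses $1+\lambda^2-\lambda c(\lambda'')=(\lambda''-\lambda)(1/\lambda''-\lambda)$. The constants depend only on $b$, $m$ and a bound for the total mass.

In particular, $\pi_t\to\delta_{\lambda_{\max}}$ as $t\to-\infty$. Similarly, $X(t)\ge c(\lambda')t-C$ for $t\ge0$ whenever $\lambda_{\min}<\lambda'\le\lambda_*$. So $\pi_t\to\delta_{\lambda_{\min}}$ as $t\to+\infty$.

## 5. Construction of $u_\nu$

Put $u_0=0$ and $\delta_\pm=\delta_{\pm\lambda_*}$. For $\nu\ne0$ define
$$\ell_+(\nu)=\max(0,\lambda_{\max}),\qquad\ell_-(\nu)=\max(0,-\lambda_{\min}).$$

A *splitting* $\nu=\nu_++\nu_-+\nu_c$ is chosen as follows. If $\ell_+>0$, let $\nu_+=\nu|_{(b_+,\lambda_*]}$ for some $b_+\in(0,\ell_+)$, and define $X_+,\pi^+,W_+$ from $\nu_+$ by (2). If $\ell_+=0$, put $\nu_+=0$, $W_+=0$ and $X_+=-\infty$. Define $\nu_-,X_-,\pi^-,W_-$ by reflection. Set
$$w=v_{\nu_c},\qquad U_\nu=\min(1,W_++W_-+w).$$
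By (8), there are $\eta\in(0,1)$ and $T_0<0$ such that, for $t\le T_0$,
$$\min(W_+,W_-)\le e^{\eta t}\ \text{ on }\mathbb R,\qquad w\le e^{\eta t}\ \text{ on }[X_+(t),X_-(t)].\tag{9}$$
If $\ell_+>0$, then as $t\to-\infty$,
$$X_+'\to c(\ell_+),\qquad X_+(t)-c^*t\to\lambda_*^{-1}\log\nu(\{\lambda_*\})\in[-\infty,\infty).\tag{10}$$
The second limit follows from (2) by dominated convergence.

Every sequence $(t_k,x_k)$ with $t_k\to-\infty$ has a subsequence of one of two types.

* **Gap type:** $x_k-X_+(t_k)\to\infty$ and $X_-(t_k)-x_k\to\infty$. Then $U_\nu\to0$. By Lemma 4, for each $\ell<\lambda_*$ the contribution of $\sigma=\nu|_{[-\ell,\ell]}$ to $U_\nu$ is $(1+o(1))v_\sigma$.
* **Front type:** $x_k-X_+(t_k)\to y\in[-\infty,\infty)$, or the mirror image of this. In the first case $U_\nu\to\varphi_{\ell_+}(y)$. We will not treat the mirror case separately.

Write $A\preceq B$ if $\limsup_{t\to-\infty}\sup_xA/B\le1$, and $A\approx B$ if also $B\preceq A$. Changing the splitting changes $X_\pm$ by $o(1)$, by (8). The description above then shows that $U_\nu$ is independent of the splitting up to $\approx$.

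Fix a smooth concave function $H$ with $H(r)=r$ for $r\le1$ and $H(r)=2$ for $r\ge3$. Put $\tilde w=e^{\eta t}H(e^{-\eta t}w)$. The same description gives $W_++W_-+\tilde w\approx U_\nu$.

**Lemma 7.** *Given $b,\eta,T_0$, there is $T\le T_0$ with the following property. Let $W_\pm$ be zero or mixtures with measures in $\pm[b,\lambda_*]$. Let $w\ge0$ be any solution of the linear equation on $[s,T]\times\mathbb R$ such that* (9) *holds there. Let $0\le z\le1$ solve* (1)*, with $z\le e^\varepsilon(W_++W_-+\tilde w)$ at time $s$, where $\varepsilon\in[0,1]$. Then on $[s,T]$,*
$$z\le e^{Cd_+}W_++e^{Cd_-}W_-+e^d\tilde w,\tag{11}$$
*where $d=\varepsilon+2e^{\eta t/2}/\eta$, $d_\pm=d+F(\pi_t^\pm)-F(\pi_s^\pm)$ and $C=C(f,b)$.*

*If $|w_x|\le w$, the same holds with both inequalities for $z$ reversed and the exponents $\varepsilon,Cd_\pm,d$ negated.*

*Proof.* Put $\delta=e^{\eta t}$, $j=e^{\eta t/2}$ and $r=w/\delta$. Then
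$$\tilde w_t-\tilde w_{xx}-\tilde w=(\eta-1)\delta\,(H(r)-rH'(r))-H''(r)w_x^2/\delta.$$
This vanishes where $w\le\delta$. Elsewhere $W_++W_-\ge1/2$ by (9). There the expression is at least $-C\delta$, and it is at most $C\delta$ if $|w_x|\le w$.

Let $S_+,S_-$ be the upper barriers of Lemma 6 for $W_+,W_-$, and set
$$S=S_++S_-+\exp\Big(\varepsilon+\int_s^tj\Big)\tilde w.$$
The third summand and the smaller of the first two are $O(\delta)$. We have $|f(q+q')-f(q)-f(q')|\le Cqq'$ and $|f(q)-q|\le Cq^2$ for bounded $q,q'\ge0$. It follows that $\mathcal N[S]\ge(j-C\delta)S\ge0$ if $T$ is sufficiently negative. Comparison proves (11). The lower barriers give the reverse estimate in the same way. ∎

Solve (1) with data $U_\nu(s,\cdot)$ at time $s$, and let $s\to-\infty$ along a subsequence. Lemma 7 produces $u_\nu\in\mathcal S$ with
$$u_\nu\approx U_\nu.$$
It satisfies (11) and its reverse with $\varepsilon=0$ and $s=-\infty$.

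**Lemma 8.** *Let $0\le z\le1$ be an entire solution. If $z\preceq U_\nu$, then $z\le u_\nu$. If $U_\nu\preceq z$, then $u_\nu\le z$.*

*Proof.* Write $u=u_\nu$ and fix $\tau>0$. If $t_k\to-\infty$ and $\limsup u(t_k+\tau,x_k)<1$, then
$$\liminf u(t_k+\tau,x_k)/u(t_k,x_k)>1.$$
For front type, this follows from (10) and $\varphi_{\ell_+}'<0$. For gap type, the normalized limits solve the linear equation, and (T5) gives the lower bound $e^\tau$.

Choose $\delta,\gamma>0$ with $f'\le-\gamma$ on $[1-\delta,1]$. Put $D=z-u(\cdot+\tau,\cdot)$ in the first case, and $D=u-z(\cdot+\tau,\cdot)$ in the second. For sufficiently negative $t$, $D$ can be positive only where both of its terms exceed $1-\delta$. Thus $D^+$ is a bounded ancient subsolution of $D_t=D_{xx}-\gamma D$, and so it vanishes. By comparison, $D\le0$ for all times. Let $\tau\downarrow0$. ∎

Hence $u_\nu$ is the only entire solution with $u_\nu\approx U_\nu$. Properties (a) and (b) of Theorem 1 follow.

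Call a weak convergence $\nu^k\to\nu\ne0$ *tame* if, for each sign, $\ell_\pm(\nu^k)\to\ell_\pm(\nu)$, with $\ell_\pm(\nu^k)=0$ whenever $\ell_\pm(\nu)=0$.

**Lemma 9.** *Tame convergence implies $u_{\nu^k}\to u_\nu$.*

*Proof.* For large $k$, split all the measures at the same points, chosen not to be atoms of $\nu$. By (8), condition (9) holds uniformly in $k$. Every term of (11) and its reverse converges. This includes $F(\pi_{-\infty}^\pm)$, because $\ell_\pm(\nu^k)\to\ell_\pm(\nu)$. So every limit $z$ satisfies $z\approx U_\nu$, and Lemma 8 applies. ∎

## 6. Three comparison lemmas

Let $\sigma$ be compactly supported in $(-\lambda_*,\lambda_*)$. Say that $z$ *dominates the tail of $\sigma$* if $\liminf z/v_\sigma\ge1$ along every sequence on which $t\to-\infty$ and $v_\sigma\to0$. The condition is void for $\sigma=0$.

If $\sigma\le\sigma'$ are two such measures, then $u_{\sigma'}$ dominates the tail of $\sigma$. Indeed, $u_{\sigma'}=(1+o(1))v_{\sigma'}$ on sequences of gap type, and it is bounded away from zero on sequences of front type.

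**Lemma 10.** *Let $z\in\mathcal S$, $\nu\in\mathcal M$ and $m_\pm=\nu(\{\pm\lambda_*\})$. Suppose that $z\ge A_\pm:=u_{m_\pm\delta_\pm}$. Suppose also that $z$ dominates the tail of $\nu|_{[-\ell,\ell]}$ for a sequence $\ell\uparrow\lambda_*$. Then $z\ge u_\nu$.*

*Proof.* By Lemma 9, we may assume $\nu=\sigma+m_+\delta_++m_-\delta_-\ne0$, with $\sigma$ compactly supported in $(-\lambda_*,\lambda_*)$. Put $v=v_\sigma$. By Lemma 8, it suffices to prove $\liminf z/U_\nu\ge1$ along sequences of each type.

*Gap type.* By (10), $U_\nu=(1+o(1))(v+A_++A_-)$. We may assume $z\le U_\nu$ at $(t_k,x_k)$. Translate $z,v,A_\pm$ to this point and divide by $U_\nu(t_k,x_k)$. Their limits solve the linear equation, and the limit of $z$ dominates each of the other three.

The Widder measures of those three are carried by the disjoint sets $\operatorname{supp}\sigma$, $\{1/\lambda_*\}$ and $\{-1/\lambda_*\}$. By (T5), the limit of $z$ dominates their sum.

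*Front type.* If $m_+>0$, use $z\ge A_+$ and (10). Suppose $m_+=0$, so that $\lambda:=\ell_+<\lambda_*$.

If $y=-\infty$, then $v(t_k,x_k)\to\infty$. For small fixed $\delta$, choose $s_k$ with $v(s_k,x_k)=\delta$. Then $t_k-s_k\to\infty$, and $z(s_k,x_k)\ge\delta/2$ for large $k$. By (T3) and (T2), $z(t_k,x_k)\to1$.

If $y$ is finite, translate to $(t_k,X_+(t_k))$. Then $v$ converges to $a(\lambda)e_\lambda$. Let $z_\infty$ be a limit of $z$. For each $\varepsilon\in(0,1)$, we have $z_\infty\ge(1-\varepsilon)a(\lambda)e_\lambda$ wherever $e_\lambda$ is small enough. Choose $\alpha\in(0,1)$ with $(1+\alpha)\lambda^2<1$. For large $M$, the function
$$\big((1-\varepsilon)a(\lambda)e^{-\lambda\xi}-Me^{-(1+\alpha)\lambda\xi}\big)^+,\qquad\xi=x-c(\lambda)t,$$
is a subsolution lying below $z_\infty$ at all times.

In the moving frame, the solution starting from it increases to a stationary solution, which also lies below $z_\infty$. By (T1), this is either $1$ or $\varphi_\lambda(\xi-h)$ with $e^{\lambda h}\ge1-\varepsilon$. Letting $\varepsilon\downarrow0$ gives $z_\infty(0,y)\ge\varphi_\lambda(y)$. ∎

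Consequently,
$$\nu\le\nu'\ \Longrightarrow\ u_\nu\le u_{\nu'}.\tag{12}$$
For measures compactly supported in $(-\lambda_*,\lambda_*)$, this follows from Lemma 10 and the observation before it. In general, push both measures forward by $\lambda\mapsto(1-1/k)\lambda$ and use Lemma 9.

By (12), translation and (T2), for $\nu\ne0$ we have
$$u_{M\nu}(t,x)\ge u_\nu(t+\tfrac12\log M,x)\to1\quad\text{as }M\to\infty.\tag{13}$$

**Lemma 11.** *For every $\nu\in\mathcal M$, $u_{\nu+\varepsilon\delta_++\varepsilon\delta_-}\downarrow u_\nu$ as $\varepsilon\downarrow0$.*

*Proof.* By (12), the two atoms can be removed successively. So it suffices to show that $z=\lim_{\varepsilon\downarrow0}u_{\nu+\varepsilon\delta_+}$ satisfies $z\le u_\nu$. This is clear if $\nu=0$. It follows from Lemma 9 if $\ell_+(\nu)=\lambda_*$.

If $\ell_+(\nu)=0$, take $\varepsilon\delta_+$ as the plus part of the splitting. Then (9) is uniform for $\varepsilon\le1$, and $W_+\to0$. So (11) gives $z\preceq U_\nu$, and Lemma 8 applies.

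Finally, suppose $0<\ell_+(\nu)<\ell<\ell'<\lambda_*$, and let $m>0$. Split $\nu+m\delta_\ell+\varepsilon\delta_+$ with plus part $m\delta_\ell+\varepsilon\delta_+$. By (8), condition (9) is again uniform for $\varepsilon\le1$. Also $d_+\le1+2\|F\|_\infty$, and $W_+\to u_{m\delta_\ell}\le C_\ell\,m\,e_\ell$ as $\varepsilon\to0$. Thus (11) and (12) give
$$z\preceq\min\big(1,\ W_-+v_{\nu-\nu_-}+C'm\,a(\ell)e_\ell\big),$$
with $C'$ independent of $m$.

The right side is at most $U_{\nu'}$, where $\nu'=\nu+C'm\delta_\ell+m\delta_{\ell'}$ is split between $\ell$ and $\ell'$. Hence $z\le u_{\nu'}$. Let $\ell,\ell'\downarrow\ell_+(\nu)$, choosing $m$ so that $(1+C')m\to0$. Then $\nu'\to\nu$ tamely, and Lemma 9 finishes the proof. ∎

For a function $\zeta$ on $\mathbb R$, define the measure
$$\mu_n[\zeta](d\lambda)=\sqrt{n/\pi}\;e^{(1-\lambda^2)n}\,\zeta(-2\lambda n)\,d\lambda.$$
Note that
$$\mu_n[e_\kappa(-n,\cdot)]=\sqrt{n/\pi}\,e^{-n(\lambda-\kappa)^2}d\lambda.\tag{14}$$

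**Lemma 12.** *Let $0<\ell<\lambda_*$. Let $\zeta_n\ge0$ be piecewise continuous and vanish for $|x|>2\ell n$. Suppose that, along a sequence $n\to\infty$, $\sup\zeta_n\to0$ and $\mu_n[\zeta_n]\to a\sigma$ weakly. Then the solutions $z_n$ of* (1) *with $z_n(-n,\cdot)=\zeta_n$ converge to $u_\sigma$. Moreover,*
$$u_\sigma\ge v_\sigma-Cv_\sigma^{1+\alpha},\tag{15}$$
*where $C,\alpha>0$ depend only on $f$ and $\ell$.*

*Proof.* Write $\mu_n=\mu_n[\zeta_n]$, $V_n=\int e_\lambda\,d\mu_n$ and $q_n(t)=\sqrt{n/(t+n)}$. By the heat kernel formula, the solution of the linear equation with the same data is
$$v_n=q_n\int\exp\Big(-\frac{(x-2\lambda t)^2}{4(t+n)}\Big)e_\lambda(t,x)\,d\mu_n\le q_nV_n.$$
Both $v_n$ and $V_n$ converge to $v_\sigma$. Let $z$ be any limit of $z_n$.

*Upper bound.* Fix $m>0$. Apply Lemma 7 with $s=-n+1$, $W_\pm=u_{m\delta_\pm}$ and $w=v_n$. For $s\le t\le0$ we have $q_n\le\sqrt{1+|t|}$. So (8) gives (9), uniformly in $n$.

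Since $\sup\zeta_n\to0$, we have $z_n(s)\le e^{o(1)}v_n(s)$ and $\sup z_n(s)\to0$. The first bound verifies the initial inequality between the fronts, and the second verifies it outside them. Letting $n\to\infty$ gives $z\preceq U_{\sigma+m\delta_++m\delta_-}$. By Lemmas 8 and 11, $z\le u_\sigma$.

*Lower bound.* Choose $\alpha\in(0,1)$ with $\gamma:=\alpha(1-(1+\alpha)\ell^2)>0$. Put $\mathcal L=\partial_t-\partial_x^2-1$. As $|\partial_xV_n|\le\ell V_n$, we have $\mathcal LV_n^{1+\alpha}\ge\gamma V_n^{1+\alpha}$. Solve
$$k_n'+\gamma k_n=Kq_n^{1+\alpha},\qquad k_n(-n)=0.$$
The singularity at $t=-n$ is integrable, and $k_n(t)\to K/\gamma$ for each fixed $t$.

The function $S=v_n-k_nV_n^{1+\alpha}$ satisfies $\mathcal LS\le-Kv_n^{1+\alpha}$, while $\mathcal Lz_n\ge-Kz_n^{1+\alpha}$. Where $S>z_n$ we have $v_n>z_n$, and hence $\mathcal L(S-z_n)\le0$. The function $(S-z_n)^+$ is bounded on finite time intervals and has zero initial data. So $S\le z_n$.

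Therefore $z\ge v_\sigma-(K/\gamma)v_\sigma^{1+\alpha}$. Lemma 10 gives $z\ge u_\sigma$. ∎

## 7. Proof of Theorem 1

### Surjectivity

Let $u\in\mathcal S$, and put $\mu_n=\mu_n[u(-n,\cdot)]$. For $0<\ell<\lambda_*$, let $\chi_n$ be the indicator function of $[-2\ell n,2\ell n]$. As $2\ell<c^*$, (T2) gives $\sup\chi_nu(-n,\cdot)\to0$.

**Step 1: the measure.** The masses $\mu_n([-\ell,\ell])$ are bounded. Otherwise, along a subsequence, they tend to infinity and the normalized restrictions converge to some $a\sigma\ne0$. For any $M$, apply Lemma 12 to the data $M\chi_nu(-n,\cdot)/\mu_n([-\ell,\ell])$. Comparison gives $u\ge u_{M\sigma}$, contradicting (13).

Along a subsequence, therefore, $\mu_n\to a\nu_0$ vaguely on $(-\lambda_*,\lambda_*)$. From now on take $\ell$ with $\nu_0(\{-\ell,\ell\})=0$, and put $\nu^\ell=\nu_0|_{[-\ell,\ell]}$. Lemma 12, with data $\chi_nu(-n,\cdot)$, gives $u\ge u_{\nu^\ell}$.

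The measure $\nu_0$ is finite. Suppose it had infinite mass near $\lambda_*$. For any $M$, it would have submeasures of mass $M$ compactly supported in $(\lambda_*-1/k,\lambda_*)$. Then (12) and Lemma 9 would give $u\ge u_{M\delta_+}$, contradicting (13). The same argument applies at $-\lambda_*$.

Define
$$m_\pm=\max\{m\ge0:u\ge u_{m\delta_\pm}\}<\infty,\qquad\nu=\nu_0+m_+\delta_++m_-\delta_-.$$
Lemma 10 gives $u\ge u_\nu$.

**Step 2: the reverse inequality.** Fix $\varepsilon>0$. Put $m_\pm'=m_\pm+\varepsilon$ and $\nu'=\nu+\varepsilon\delta_++\varepsilon\delta_-$. Consider the data
$$\zeta_n=\chi_n\cdot\big[u+2a(\ell)(m_+'e_\ell+m_-'e_{-\ell})\big](-n,\cdot).$$
Their suprema tend to zero. The cutoff retains half of each Gaussian in (14). So Lemma 12 shows that the corresponding solutions converge to $u_\sigma$, where
$$\sigma=\nu^\ell+m_+'\delta_\ell+m_-'\delta_{-\ell}.$$
As $\ell\uparrow\lambda_*$, $\sigma$ converges tamely to $\nu'$.

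The difference $u(-n,\cdot)-\zeta_n$ has signs $+,-,+$. By (T4) and Lemma 9, at no time does $u-u_{\nu'}$ have signs $-,+,-$ at three increasing points.

By the definition of $m_+$, we have $u<u_{m_+'\delta_+}$ at some point. By comparison, such a point exists at every earlier time. By (T3), the inequality then holds on a whole left half-line. Using (12) and the mirror argument, we find that $u-u_{\nu'}$ is negative near both $-\infty$ and $+\infty$ at all sufficiently negative times.

It cannot be positive in between. Hence $u\le u_{\nu'}$ at those times, and by comparison at all times. Lemma 11 gives $u\le u_\nu$. Thus $u=u_\nu$.

### Injectivity and order

We show that $\nu$ can be recovered from $u_\nu$. By (10),
$$\lim_{t\to-\infty}u_\nu(t,\pm c^*t)=\varphi_*\big(-\lambda_*^{-1}\log\nu(\{\pm\lambda_*\})\big),\tag{16}$$
with $\varphi_*(+\infty)=0$. We claim that also
$$\mu_n[u_\nu(-n,\cdot)]\to a\nu\quad\text{vaguely on }(-\lambda_*,\lambda_*).\tag{17}$$

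Fix $\ell<\lambda_*$, and take $\ell'<\lambda_*$ close to $\lambda_*$. Sequences $(-n,x_n)$ with $|x_n|\le2\ell n$ are of gap type. So, uniformly in that region,
$$u_\nu=(1+o(1))\,v_{\nu|_{[-\ell',\ell']}}+O\big(e^{-\ell'(c^*n-|x|)}\big).$$
Here we bounded the remaining waves by $\varphi_{\ell'}$ and used (8). The error contributes to $\mu_n$ on $[-\ell,\ell]$ a density of at most
$$C\sqrt n\,\exp\big(n[\ell'(c(\ell')-c^*)-(\ell'-\ell)^2]\big).$$
This tends to zero if $\ell'$ is close enough to $\lambda_*$. Now (14) proves (17).

Together, (12), (16) and (17) prove property (c), and hence injectivity.

### Continuity

Let $\nu^k\to\nu$, and let $z$ be a limit of $u_{\nu^k}$. Adding $\varepsilon\delta_++\varepsilon\delta_-$ makes the convergence tame. So (12) and Lemmas 9 and 11 give $z\le u_\nu$.

If $m_\pm=\nu(\{\pm\lambda_*\})>0$, the restrictions of $\nu^k$ to slowly shrinking neighborhoods of $\pm\lambda_*$ converge tamely to $m_\pm\delta_\pm$. Hence $z\ge u_{m_\pm\delta_\pm}$.

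Next, (15) holds uniformly for all $\sigma$ supported in $[-\ell,\ell]$. To see this, apply Lemma 12 to $v_\sigma(-n,\cdot)\mathbf 1_{|x|\le2\ell'n}$, with $\ell<\ell'<\lambda_*$. Taking $\sigma=\nu^k|_{[-\ell,\ell]}$ shows that $z$ dominates the tail of $\nu|_{[-\ell,\ell]}$ whenever $\pm\ell$ are not atoms of $\nu$. Lemma 10 gives $z\ge u_\nu$.

Conversely, suppose $u_{\nu^k}\to u_\nu$. If the masses were unbounded, then along a subsequence they would tend to infinity and the normalized measures would converge to some $\sigma\ne0$. Then $u_\nu\ge u_{M\sigma}$ for every $M$, contradicting (13). Compactness, continuity and injectivity now give $\nu^k\to\nu$. ∎

## 8. Proof of Theorem 2

**The decay rate.** The rate is independent of $t$ by the ratio bound at the end of §2. At a fixed, sufficiently negative time, $u$ and $U_\nu$ are comparable.

If $\nu([-\lambda_*,0])>0$, then $\liminf_{x\to+\infty}U_\nu>0$. So $\Lambda=0$, and $u$ is not a transition front. If $\lambda_{\min}=\lambda_*$, then $u$ is a minimal wave and (T1) applies.

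In the remaining case, take $b\in(\lambda_{\min},\lambda_*)$ and put $\sigma=\nu|_{[0,b)}$. At each fixed time, the parameters $\lambda\ge b$ contribute $O(e^{-bx})$ to $U_\nu$. Hence Lemma 4 gives
$$U_\nu(t,x)/v_\sigma(t,x)\to1\quad\text{as }x\to+\infty.\tag{18}$$
It follows that $\Lambda=\lambda_{\min}$.

**Asymptotics when $\lambda_{\min}>0$.** We can split $\nu$ so that $U_\nu=W_\nu$. This proves $u/W_\nu\to1$ uniformly as $t\to-\infty$. If $\nu$ is a multiple of a Dirac mass, then $u=W_\nu$.

Otherwise take $b\in(\lambda_{\min},\lambda_{\max})$ and $\sigma$ as above. Use $F$ and Lemma 6 for the fixed interval $[\lambda_{\min},\lambda_*]$. Let $o_b$ be the oscillation of $F$ over probability measures on $[\lambda_{\min},b]$. By continuity, $o_b\to0$ as $b\downarrow\lambda_{\min}$. Lemma 6, with $j=0$ and $s\to-\infty$, gives
$$u\ge u_\sigma\ge e^{-Co_b}W_\sigma\quad\text{on }\mathbb R^2.\tag{19}$$

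For the upper bound, fix $\varepsilon\in(0,1/2)$ and choose $s$ with $u(s)\le e^\varepsilon W_\nu(s)$. Put $\sigma_M=\sigma+M\delta_b$. We claim that $W_\nu(s)\le e^\varepsilon W_{\sigma_M}(s)$ for large $M$. The position $X_M(s)$ of $W_{\sigma_M}$ tends to $+\infty$ with $M$. Choose $Y$ large, independently of $M$, and consider three regions.

* For $x\ge X_M(s)+Y$, the claim follows from Lemma 4 and (18).
* For $x\le X_M(s)-Y$, we have $W_{\sigma_M}\ge e^{-\varepsilon}$.
* In between, $W_{\sigma_M}$ is bounded away from zero, while $W_\nu(s,x)\to0$ as $M\to\infty$.

This proves the claim. Lemma 6 now gives
$$u\le e^{C(2\varepsilon+o_b)}W_{\sigma_M}\quad\text{for }t\ge s.\tag{20}$$

The measures $\nu,\sigma,\sigma_M$ agree on $[\lambda_{\min},b)$. For each of them, $\pi_t([b,\lambda_*])\to0$ as $t\to+\infty$. So their positions differ by $o(1)$. Since $\varphi_\lambda\le2\varphi_{\lambda'}$ for $\lambda\ge\lambda'$, the ratios of their mixtures tend to $1$ uniformly in $x$. In (19) and (20), let $t\to+\infty$, and then let $\varepsilon\downarrow0$ and $b\downarrow\lambda_{\min}$. We obtain $u/W_\nu\to1$ uniformly.

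The limits of $\pi_t$ give the limits of $X'=\langle\lambda c\rangle/\langle\lambda\rangle$ and the uniform convergence of the profiles. Parabolic estimates give convergence in $C^2(\mathbb R)$. The epigraph of $X$ is a sublevel set of the convex function $\int e_\lambda\,d\nu$, so $X$ is convex.

For $\tau>0$ and $\lambda\in\operatorname{supp}\nu$,
$$e_\lambda(0,\tau)\le1,\qquad e_\lambda(\tau,c_+\tau)\le1\le e_\lambda(\tau,c_-\tau).$$
By Theorem 1(b) and (c), $u_x\le0$ and $c_-|u_x|\le u_t\le c_+|u_x|$. The strong maximum principle gives $u_x<0$.

The convergence of the profiles gives the limits defining a transition front for large $|t|$. Monotonicity in $t$ covers the remaining bounded time interval. So $u$ is a transition front.

**The remaining case.** Suppose $\lambda_{\min}=0$ and $\nu(\{0\})=0$. For every small $b>0$, $\nu$ has a nonzero restriction compactly supported in $(0,b]$. Thus $u$ lies above transition fronts with arbitrarily large future speed. The position of a transition front is $O(1+|t|)$ by [HR, §4.4], a result valid for any bounded continuous reaction. So $u$ is not a transition front. This completes (a) and (b).

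Finally, $c_-=c_+$ forces $\nu$ to be a multiple of a Dirac mass, so $u$ is a traveling wave. This proves (c). ∎

**Remark.** For concave $f$, the conjecture recalled in [HR], that every entire solution *belongs to* the family of [HN], is false. Taking the closure, as in [GWZ], is necessary.

Indeed, by the upper bound recalled in [HR, §1], each member of that family is at most the sum of two minimal waves and $\int e_\lambda\,d\mu$, for a finite measure $\mu$ on $(-1,1)$. By (17), its measure $\nu$ satisfies $\int_{(-1,1)}a\,d\nu<\infty$. But $a(\lambda)\to\infty$ as $\lambda\uparrow1$, because $\varphi_\lambda\le a(\lambda)e^{-\lambda y}$ while $e^y\varphi_*(y)$ is unbounded. So there are finite measures on $[1/2,1)$ with $\int a\,d\nu=\infty$, and they give transition fronts outside that family.
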